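\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\vep{\varepsilon}
\newcommand\vp{\varphi}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}
\newcommand\e{\mathrm{e}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\One{\mathbf{1}}
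\newcommand\norm[2]{\Vert #1\Vert_{#2}}
\newcommand\opnorm[2]{|\!|\!| #1 |\!|\!|_{#2}}
\newcommand\prodo[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Spectral cluster and Strichartz estimates]
{Spectral cluster and Strichartz estimates\\
under lower bounds on the Ricci curvature\\ and the injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete Riemannian manifold with a lower bound on the Ricci
curvature and a positive lower bound on the injectivity radius. We prove
that Sogge's spectral cluster estimates, and the Strichartz estimates for the
wave and Schr\"odinger equations, hold on $M$ in every dimension, with the
exponents of the smooth compact case up to an arbitrarily small loss.
We deduce a multiplier theorem of Cheeger--Gromov--Taylor type with the
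Euclidean order of smoothness, in the Stein--Tomas range.
\par
The cluster and wave estimates were known under two-sided bounds on the
sectional curvature. The cluster estimates fail by a power of the frequency
if either of our assumptions is dropped.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that some basic estimates for functions of the Laplacian,
whose classical proofs rest on a parametrix for the wave equation, need no
control on the curvature other than a lower bound for the Ricci tensor.

Let $M$ be a complete connected Riemannian manifold of dimension $n\geq2$,
compact or not, with Riemannian measure $\mu$ and nonnegative
Laplace--Beltrami operator $\cL$. As in \cite{MMV}, the expression
\emph{bounded geometry} will mean only that
\begin{equation} \label{f: bg}
\Ric(M)\geq-\kappa^2 \qquad\hbox{and}\qquad \inj(M)\geq\iota>0.
\end{equation}

J.~Cheeger, M.~Gromov and M.~Taylor \cite{CGT,T1} proved a multiplier theorem
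for $\cL$ assuming bounds on the curvature tensor and its derivatives.
G.~Mauceri, S.~Meda and M.~Vallarino \cite{MMV} extended it to manifolds
satisfying (\ref{f: bg}) and a decay condition on the heat kernel; see also
\cite{T2}. They point out that the eikonal equation and the Hadamard
parametrix are not at their disposal, and they use the heat semigroup instead.
This leaves aside the results which depend on the dispersion of waves.

We recall the main ones. Set
$$
q_n=\frac{2(n+1)}{n-1},\qquad
\gamma(q)=\max\Bigl(\frac{n-1}{2}\Bigl(\frac12-\frac1q\Bigr),\
n\Bigl(\frac12-\frac1q\Bigr)-\frac12\Bigr).
$$
If $M$ is compact, then C.D.~Sogge \cite{So} proved the sharp estimate
\begin{equation} \label{f: Sogge}
\norm{\One_{[\la,\la+1]}(\sqrt\cL)f}{q}\leq C\,\la^{\gamma(q)}\,\norm{f}{2}
\qquad\forall\la\geq1\quad\forall q\in[2,\infty],
\end{equation}
which is the analogue of the Stein--Tomas restriction theorem. Say that the
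pair $(r,q)$ is \emph{$d$-admissible} if $2\leq r\leq\infty$,
$2\leq q<\infty$ and $2/r+d/q=d/2$. The Strichartz estimates
\begin{equation} \label{f: Str}
\norm{\e^{it\cL^{\nu/2}}f}{L^r([0,1];L^q(M))}
\leq C\,\norm{(1+\cL)^{s/2}f}{2}
\end{equation}
hold on compact manifolds with $s=n(1/2-1/q)-1/r$, for $\nu=1$ and
$(n-1)$-admissible pairs (see \cite{MSS,KT}), and for $\nu=2$ and
$n$-admissible pairs \cite{BGT}.

These estimates are sensitive to the regularity of the metric.
H.F.~Smith \cite{Sm1,Sm2} and D.~Tataru \cite{Ta} extended the cluster and
wave estimates to $C^{1,1}$ metrics. In every lower H\"older class they fail
by a power of the frequency \cite{SmS,ST1}. The result closest to ours is due
to Y.~Chen and Smith \cite{CS}, who replaced the $C^{1,1}$ assumption by a
two-sided bound on the sectional curvature. Under (\ref{f: bg}) the curvature
may be arbitrarily large. The theorem of M.~Anderson and Cheeger \cite{AC}
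controls just one derivative of the metric, in $L^p$ for finite $p$, whereas
there are counterexamples even among Lipschitz metrics.

Our main results, Theorems~\ref{t: cluster} and~\ref{t: Str}, state that
nevertheless (\ref{f: Sogge}) and (\ref{f: Str}) hold on every manifold with
bounded geometry, with $\gamma(q)$ and $s$ increased by an arbitrarily small
amount. The constants depend on $M$ only through $n$, $\kappa$ and $\iota$.
Neither condition in (\ref{f: bg}) may be omitted (Remark~\ref{r: sharp}).
We do not know whether the small loss, which is absent from \cite{CS}, is
necessary. It does not affect the application to multipliers:
Theorem~\ref{t: mult} requires smoothness of order $s>n(1/p-1/2)$ on $L^p(M)$,
for $1<p\leq q_n'$, exactly as on $\BR^n$.

The proof has two parts. First we average the metric at a scale $\de$ slightly
smaller than $\la^{-1/2}$. Distance functions are almost one derivative more
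regular than the metric, and their averages almost solve the eikonal equation
of the averaged metric. This yields dispersive estimates for the averaged
Laplacian. The difficulty lies in the return to $\cL$. At frequency $\la$ the
two operators may differ by about $\la^{3/2}$, while only errors of size $\la$
are harmless. We pass from one to the other through dyadic scales. By Bochner's
formula, the increment between consecutive scales is essentially
\emph{nonnegative}. By the eikonal equations at the two scales, it is
essentially a \emph{derivative along the flow}. Together, these facts show that
its quadratic form has size about $\la$ on approximate eigenfunctions
(Proposition~\ref{p: increment}).

Wave packets and smoothing at the scale $\la^{-1/2}$ come from
\cite{CF,Sm1,Ta}. The extra regularity of distance functions is used in
\cite{AC}, and a related gain for null hypersurfaces is central to
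\cite{KR,ST2}. We also borrow a commutator estimate from \cite{CET} and the
idea of smooth perturbations from T.~Kato \cite{Ka}. The comparison between
consecutive scales appears to be new.

The letters $C$ and $c$ stand for positive constants whose value may change
at each occurrence. Unless otherwise stated, they depend on $M$ only through
$n$, $\kappa$ and $\iota$.

\section{Notation and preliminary estimates} \label{s: prelim}

Assume that $M$ satisfies (\ref{f: bg}). Then $\mu$ is locally doubling, balls
of radius $r\leq2$ have volume comparable to $r^n$, and, by \cite{LY},
\begin{equation} \label{f: ultra}
\opnorm{\e^{-t\cL}}{p;q}\leq C\,t^{-n(1/p-1/q)/2}
\qquad\forall t\in(0,1],\quad 1\leq p\leq q\leq\infty.
\end{equation}
Here $\opnorm{\cdot}{p;q}$ is the operator norm from $L^p$ to $L^q$.
Inequalities between symmetric operators are meant in the sense of quadratic
forms, and $\wh f(t)=\int f(s)\,\e^{-ist}\wrt s$.

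In this section and the next we fix $\vep$ in $(0,1/100)$, allow constants to
depend on it, and suppose that $\la$ is sufficiently large. We set
$$
R=\la^\vep\qquad\hbox{and}\qquad\La=R\la,
$$
and write $Y\preceq Z$ if $Y\leq CR^cZ$, with $c$ depending only on $n$.

Subsection~\ref{ss: reg} introduces regularisations $H_0,\ldots,H_J$ of $\cL$
in a chart, and Subsection~\ref{ss: packets} describes their action on wave
packets. In Subsection~\ref{ss: kernels} we prove the desired estimates for
$H_J$, and in Subsection~\ref{ss: comparison} we compare $H_J$ with $H_0$.

\subsection{Regularisation of the metric} \label{ss: reg}

Denote by $B_r$ the ball in $\BR^n$ with centre $0$ and radius $r$. For finite
$p>n$, the $W^{1,p}$ harmonic radius of $M$ has a positive lower bound
depending only on $n,\kappa,\iota,p$ and the prescribed accuracy
\cite{AC,HH}. Our main results are unaffected if we multiply the metric by a
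large constant. Thus we may assume that $\Ric(M)\geq-1$, that
$\inj(M)\geq100$, and that every point is the origin of harmonic coordinates
ranging over $B_5$, in which the matrix $a=(g^{kl})$ satisfies
\begin{equation} \label{f: AC}
1/2\leq a\leq2,\qquad \norm{\nabla a}{L^{n/\vep}(B_5)}\leq C.
\end{equation}
In particular, $a$ is bounded in $C^{0,1-\vep}$. We fix such a chart. In it
$\cL=-a^{kl}\partial_k\partial_l$. The symbols $\nabla$, $\Div$ and $\Delta$
will have their Euclidean meaning, and $a[\xi]$ stands for $a\xi\cdot\xi$.

\begin{lemma} \label{l: distance}
Suppose that $x_0$ is in $B_4$ and that $a(x_0)[\xi]=1$. Then there exists a
smooth function $\rho$ on $B_5$, depending continuously on $(x_0,\xi)$, such that
$$
a[\nabla\rho]=1,\qquad \nabla\rho(x_0)=\xi,\qquad
\norm{\rho}{C^{1,1-\vep}(B_4)}\leq C.
$$
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from $z=\exp_{x_0}(-20\,a(x_0)\xi)$. The chart has
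diameter less than $15$, so $5\leq\rho\leq35$ on it, $\rho$ is smooth, and the
two identities hold. By Laplacian comparison, $\cL\rho\geq-C$. Given $x$ in
$B_5$, prolong the minimising geodesic from $z$ to $x$ by one unit, to a point
$z'$. Then $\rho+d(\cdot,z')$ has a minimum at $x$, whence
$\cL\rho(x)\leq-\cL d(\cdot,z')(x)\leq C$. Thus
$a^{kl}\partial_k\partial_l\rho$ is bounded. The conclusion follows from the
interior $W^{2,n/\vep}$ estimate \cite[Thm~9.11]{GT} and Sobolev's embedding.
\end{proof}

To exploit Bochner's formula we need averages adapted to the metric. Fix a
smooth nonnegative radial function $\eta$, supported in $B_1$, with
integral~$1$. For $\la^{-1}\leq\de\leq2\la^{-1/2}$, denote by $G_\de$ the
convolution of $a^{1/2}$ with $\de^{-n}\eta(\cdot/\de)$, and define
$$
f_\de(x)=\int f\bigl(x+\de\,G_\de(x)y\bigr)\,\eta(y)\wrt y
\qquad\forall x\in B_3.
$$
We write $F=O_\de(K)$ if, for every $m\geq0$, the derivatives of $F$ of order
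$m$ are bounded by $C_mK\de^{-m}$. The map $f\mapsto f_\de$ fixes affine
functions. Its kernel is $O_\de(\de^{-n})$, and vanishes at distance greater
than $2\de$ from the diagonal. Hence
\begin{equation} \label{f: local}
|f|\leq K\ \hbox{ on }x_0+B_{3\de}\quad\Longrightarrow\quad
f_\de=O_\de(K)\ \hbox{ on }x_0+B_\de.
\end{equation}
This implication remains true if $\eta(y)$ is replaced by $y_l\,\eta(y)$.

\begin{lemma} \label{l: reg}
Suppose that $\la^{-1}\leq\de\leq\la^{-1/2}$, and that $\rho$ is as in
Lemma~\ref{l: distance}. The following hold on $B_3$:
\begin{enumerate}
\item[(i)] $|a_\de-a|+|\nabla\rho_\de-\nabla\rho|\leq CR\de$, the functions
$\nabla a_\de$ and $\nabla^2\rho_\de$ are $O_\de(R)$, and
$$
a_{2\de}-a_\de=O_\de(R\de),\qquad \rho_{2\de}-\rho_\de=O_\de(R\de^2);
$$
\item[(ii)] $a_\de[\nabla\rho_\de]=1+O_\de(R^2\de^2)$;
\item[(iii)] $a_{2\de}-a_\de\geq-C_0R^2\de^2$ for some constant $C_0$.
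\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\de^{-\vep}\leq R$. Fix $x_0$ in $B_3$. To prove (i), apply
(\ref{f: local}) to $a-a(x_0)$ and to $\rho$ minus its first order Taylor
polynomial at $x_0$.

Next we prove (ii), arguing as in \cite{CET}. Since $\eta$ is even,
$$
\partial_l\rho_\de(x)-(\partial_l\rho)_\de(x)
=\de\int\bigl(\partial_lG_\de(x)y\bigr)\cdot
\bigl[\nabla\rho(x+\de G_\de(x)y)-\nabla\rho(x_0)\bigr]\eta(y)\wrt y.
$$
This is $O_\de(R^2\de^2)$ near $x_0$, because $\nabla G_\de=O_\de(R)$. Set
$U=(a,\nabla\rho)$, $U_0=U(x_0)$ and $F(a,\xi)=a[\xi]$. Since $F(U)=1$,
Taylor's formula gives $|F'(U_0)(U-U_0)|\leq CR^2\de^2$ on $x_0+B_{3\de}$.
By (\ref{f: local}),
$$
F'(U_0)(U_\de-U_0)=O_\de(R^2\de^2)\qquad\hbox{and}\qquad
U_\de-U_0=O_\de(R\de).
$$
Expanding the polynomial $F$ at $U_0$, we get $F(U_\de)=1+O_\de(R^2\de^2)$,
and (ii) follows.

Finally we prove (iii). Fix a unit vector $\xi$, and set $f=a[\xi]$. This is
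the squared Riemannian length of the differential of the harmonic function
$x\mapsto\xi\cdot x$. By Bochner's formula,
$a^{kl}\partial_k\partial_lf\geq-C$. Set $G=a(x_0)^{1/2}$ and
$$
I(r)=\int f(x_0+rGy)\,\eta(y)\wrt y.
$$
The probability densities defining $I(r)$ and $f_r(x_0)$ differ by at most
$CRr$ in $L^1$, and $f$ oscillates by at most $CRr$ on their supports. Hence
$|I(r)-f_r(x_0)|\leq CR^2r^2$, and it suffices to show that
$I'(r)\geq-CR^2r$ on $[\de,2\de]$. Write $y\,\eta(y)=-\nabla\eta_1(y)$, where
$\eta_1$ is nonnegative and supported in $B_1$. Then
$$
I'(r)=r\int a^{kl}(x_0)\,(\partial_k\partial_lf)(x_0+rGy)\,\eta_1(y)\wrt y.
$$
If we replace $a^{kl}(x_0)$ by $a^{kl}(x_0+rGy)$, the integral becomes at least
$-C$. After one integration by parts, the error in this replacement is at most
$$
Cr^{-n}\int_{x_0+B_{2r}}\bigl(|\nabla a|+r^{-\vep}\bigr)\,|\nabla a|\wrt x
\leq Cr^{-2\vep}\leq CR^2,
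$$
by (\ref{f: AC}) and H\"older's inequality, as required.
\end{proof}

Set $\de_j=2^j/\la$, and let $J$ be the largest integer such that
$\la\de_J^2\leq R^{-8}$. Set also $h=1/(4J+4)$ and $r_j=3-4h(j+1)$, so that
$r_{-1}=3$ and $r_J=2$. Since $J\leq C\log\la$,
\begin{equation} \label{f: small}
R\La\de_j^2\leq R^{-6}\quad(0\leq j\leq J)\qquad\hbox{and}\qquad 1/h\leq R.
\end{equation}
For $-1\leq j<J$ choose $\zeta_j=O_h(1)$, with values in $[0,1]$, equal to $1$
on $B_{r_{j+1}}$ and supported in $B_{r_j-3h}$. Let $a^{(-1)}$ be the identity
matrix, and define
$$
a^{(j+1)}=\zeta_j\,a_{\de_{j+1}}+(1-\zeta_j)\,a^{(j)},\qquad
H_j=-\Div\bigl(a^{(j)}\nabla\,\cdot\,\bigr).
$$
For $0\leq j\leq J$ we have $1/2\leq a^{(j)}\leq2$ and $a^{(j)}=O_{1/\la}(1)$
on $\BR^n$, and $a^{(j)}=a_{\de_j}$ on $B_{r_j}$. The operators $H_j$ are self
adjoint on $L^2(\BR^n)$. By rescaling and elliptic regularity, for each real $N$
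\begin{equation} \label{f: Sob}
\norm{u}{(N)}:=\norm{(1-\la^{-2}\Delta)^{N/2}u}{2}
\asymp\norm{(1+\la^{-2}H_j)^{N/2}u}{2},
\end{equation}
uniformly in $\la$ and $j$.

\subsection{Wave packets} \label{ss: packets}

Here we fix $j$ in $\{0,\ldots,J\}$, and write $H$ and $\de$ instead of $H_j$
and $\de_j$. Denote by $\Phi_t$ the Hamiltonian flow of
$P(x,\xi)=a^{(j)}(x)[\xi]$.

\begin{definition}
Suppose that $\la^{-1}\leq\si\leq\de$. A \emph{packet} of width $\si$ at the
point $X=(x,\xi)$ of $\BR^{2n}$ is a function
$$
y\mapsto\si^{-n/2}\,\e^{i\xi\cdot(y-x)}\,A\bigl((y-x)/\si\bigr),
$$
where $A$ is supported in $\overline{B_1}$, and its derivatives satisfy bounds
independent of $\la$, $j$, $\si$, $X$ and time. We say that $X$ is
\emph{interior} if $|x|\leq r_j-h$ and $0<|\xi|\leq\La$.
\end{definition}

An error is \emph{negligible} if, for any prescribed $N$, we can arrange that
its norm $\norm{\cdot}{(N)}$ is at most $C\la^{-N}$. The bounds on the packets
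involved may depend on $N$.

Suppose that $\{\vp_X\}$ is a measurable family of packets of width $\si$, with
$\vp_X$ at $X$. Integration by parts gives, for even $N\geq0$,
\begin{equation} \label{f: high}
\norm{\vp_X}{(-N)}\leq C\,(\la/|\xi|)^N.
\end{equation}
It also gives $|\prodo{\vp_X}{\vp_{X'}}|\leq C(1+\si|\xi-\xi'|)^{-n-1}$, and
this product vanishes if $|x-x'|>2\si$. Hence, by Schur's test,
\begin{equation} \label{f: Bessel}
\Bigl\Vert\int c(X)\,\vp_X\wrt X\Bigr\Vert_2\leq C\,\norm{c}{L^2(\BR^{2n})}.
\end{equation}
By Liouville's theorem, (\ref{f: Bessel}) holds also when $\vp_X$ is a packet
at $\Phi_t(X)$.

To an interior point $X=(x_0,\xi_0)$ we associate the number
$k=a(x_0)[\xi_0]^{1/2}$, the function $\rho$ of Lemma~\ref{l: distance} with
$\nabla\rho(x_0)=\xi_0/k$, and the \emph{phase} $\Theta=k\rho_\de$. By
Lemma~\ref{l: reg},
\begin{equation} \label{f: phase}
\nabla\Theta=O_\de(\La),\qquad \nabla^2\Theta=O_\de(R\La),\qquad
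a_\de[\nabla\Theta]=k^2+O_\de(R^2\La^2\de^2).
\end{equation}

\begin{lemma} \label{l: flow}
Suppose that $(x(t),\xi(t))$ and $(x'(t),\xi'(t))$ are the trajectories of the
interior points $(x_0,\xi_0)$ and $(x_0,\xi_0+v)$, and that $\Theta$ is the
phase of the first point. If $|t|\leq\de^2/R$, then
\begin{enumerate}
\item[(i)] $|\xi(t)-\nabla\Theta(x(t))|\leq C/\de$;
\item[(ii)] $|t|\,|v|\leq C\,\bigl(|x'(t)-x(t)|+|t|/\de\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $P$ is conserved, $|\xi'(t)|\leq C\La$. By (\ref{f: small}),
$|x'(t)-x_0|\leq CR^{-8}<h/2$, so the trajectories stay where
$a^{(j)}=a_\de$. The vector $z=\xi'-\nabla\Theta(x')$ satisfies
$$
\dot z=-P_x(x',\xi')-\nabla^2\Theta(x')\,P_\xi(x',\xi').
$$
Replacing $\xi'$ by $\nabla\Theta(x')$ changes the right hand side by at most
$CR\La|z|$, and turns it into $-\nabla(a_\de[\nabla\Theta])(x')$. Since
$R\La\de\leq1/\de$, we deduce from (\ref{f: phase}) and
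Lemma~\ref{l: reg}~(i) that
$$
|\dot z|\leq CR\La\,(|z|+1/\de)\qquad\hbox{and}\qquad|z(0)-v|\leq C/\de.
$$
Now $R\La|t|\leq1/R$, so Gronwall's lemma gives
$|z(t)-v|\leq C(|v|/R+1/\de)$. The case $v=0$ is (i). Next,
$\dot x'=2a_\de(x')z+2(a_\de\nabla\Theta)(x')$, and similarly for $x$. Therefore
$$
\bigl|\dot x'-\dot x-2a_\de(x_0)v\bigr|
\leq C\,\bigl(|v|/R+1/\de+R\La\,|x'-x|\bigr).
$$
By Gronwall's lemma $|x'-x|\leq C|t|(|v|+1/\de)$, so the last term on the right
is dominated by the other two. Integrating in time, we obtain (ii).
\end{proof}

By (i), (\ref{f: small}) and (\ref{f: phase}), the function
$\Theta(y)-\Theta(x(t))-\xi(t)\cdot(y-x(t))$ is $O_\si(1)$ on $x(t)+B_\si$.
Thus the packets at $\Phi_t(X)$ are precisely the functions $\e^{i\Theta}U$
with $U=O_\si(\si^{-n/2})$ supported in $x(t)+\overline{B_\si}$.

\begin{proposition} \label{p: WKB}
Suppose that $\vp$ is a packet of width $\si$ at an interior point $X$. For
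$|t|\leq\si^2/R$ there exist packets $\vp(t)$ of width $\si$ at $\Phi_t(X)$
such that $\vp(0)=\vp$, and both $(i\partial_t-H)\vp(t)$ and
$\vp(t)-\e^{-itH}\vp$ are negligible.
\end{proposition}

\begin{proof}
We look for $\vp(t)=\si^{-n/2}\e^{i(\Theta-k^2t)}U$, with
$U(t,y)=A(t,(y-x(t))/\si)$. Then $(i\partial_t-H)\vp(t)$ is
$\si^{-n/2}\e^{i(\Theta-k^2t)}$ times
$$
i\partial_tA+\Div(a_\de\nabla U)+i(2a_\de\nabla\Theta-\dot x)\cdot\nabla U
+\bigl(i\Div(a_\de\nabla\Theta)+k^2-a_\de[\nabla\Theta]\bigr)U.
$$
On $x(t)+B_\si$ the vector $2a_\de\nabla\Theta-\dot x$ is $O_\si(\si^{-1})$,
and the coefficient of $U$ is $O_\si(\si^{-2})$, by Lemma~\ref{l: flow}~(i),
(\ref{f: small}) and (\ref{f: phase}). Hence the expression above equals
$i\partial_tA+\si^{-2}\cE_tA$, where $\cE_t$ is a second order differential
operator whose coefficients are bounded in $C^\infty(\overline{B_1})$. Let
$A_0$ be the amplitude determined by $\vp$, regarded as constant in time, and set
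$$
A_{l+1}(t)=i\si^{-2}\int_0^t\cE_sA_l(s)\wrt s,\qquad A=A_0+\cdots+A_m.
$$
Each $A_l$ is supported in $\overline{B_1}$, and $R^lA_l$ is bounded in
$C^\infty$. The residual $\si^{-2}\cE_tA_m$ gives a negligible error for large
$m$. The last assertion follows from Duhamel's formula and (\ref{f: Sob}).
\end{proof}

\subsection{Estimates for the regularised operator} \label{ss: kernels}

In this subsection $H=H_J$ and $T_*=\de_J^2/R$, so that
$T_*\asymp R^{-9}\la^{-1}$. We write $\opnorm{\cdot}{*}$ for the operator norm
from $L^1(B_1)$ to $L^\infty(\BR^n)$. By (\ref{f: Sob}) and Sobolev's embedding,
\begin{equation} \label{f: trivial}
\opnorm{F(H)}{1;\infty}\leq C\la^n\,\sup_{E\geq0}\,(1+E/\la^2)^{n}\,|F(E)|.
\end{equation}

\begin{lemma} \label{l: kernels}
Suppose that $\la^{-2}\leq T\leq T_*$, that $E\asymp\la^2$, that $\vartheta$
ranges in a bounded subset of $C_c^\infty((-1,1)\setminus\{0\})$, and that
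$\chi$ is in $C_c^\infty(0,\infty)$. Set
$K_{T,E}=\int\vartheta(t/T)\,\e^{-it(H-E)}\wrt t$. Then
\begin{enumerate}
\item[(i)] $\opnorm{\e^{-H/\la^2}\e^{\pm iTH}}{*}\preceq T^{-n/2}$;
\item[(ii)] $\opnorm{K_{T,E}}{*}\preceq\la^{-1}\,T^{-(n-1)/2}$;
\item[(iii)] $\opnorm{\e^{is\sqrt H}\chi(H/\la^2)}{*}
\preceq\la^n(\la|s|)^{-(n-1)/2}$ for $0<|s|\leq R^{-10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\si=(RT)^{1/2}$. The Dirac mass at a point $y$ of $B_1$ equals
$(2\pi)^{-n}\si^{n/2}\int\vp_\xi\wrt\xi$, where $\vp_\xi$ is the packet of
width $\si$ at $(y,\xi)$ with a fixed amplitude $A$ such that $A(0)=1$. The
operators in (i) and (ii) are uniformly bounded from $\norm{\cdot}{(-N)}$ to
$\norm{\cdot}{(N)}$. By (\ref{f: high}), the contribution of $|\xi|>\La$ is
negligible. To the other packets we apply Proposition~\ref{p: WKB}. Denote by
$x(t;\xi)$ the position of $\Phi_t(y,\xi)$. Then $\si^{n/2}\vp_\xi(t)$ is
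bounded, and supported within distance $\si$ of $x(t;\xi)$.

Fix $x$ in $\BR^n$. By Lemma~\ref{l: flow}~(ii), the set of $\xi$ in $B_\La$
with $|x(T;\xi)-x|\leq\si$ has diameter at most $C\si/T\preceq T^{-1/2}$, and
the same holds at time $-T$. Since $\e^{-H/\la^2}$ is a contraction on
$L^\infty$, (i) follows.

Next we prove (ii). By (\ref{f: small}), $H-P(y,\xi)$ maps a packet at
$(y,\xi)$ to $\La/\si$ times a packet at the same point. Hence
$\norm{(H-P(y,\xi))^N\vp_\xi}{2}\leq C(\La/\si)^N$ for all $N$. Since
$K_{T,E}=T\,\wh\vartheta(T(H-E))$ and $1/T\leq\La/\si$, the spectral theorem
shows that $K_{T,E}\vp_\xi$ is negligible unless
$|P(y,\xi)-E|\leq R\La/\si$. It remains to bound the measure of the set $S$ of
all $(t,\xi)$ such that
$$
cT\leq|t|\leq T,\quad|\xi|\leq\La,\quad|P(y,\xi)-E|\leq R\La/\si,\quad
|x(t;\xi)-x|\leq\si.
$$
By homogeneity, $x(t;\xi)=x(T;t\xi/T)$. By Lemma~\ref{l: flow}~(ii), as
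$(t,\xi)$ varies in $S$, the vector $t\xi$ ranges in a set of diameter at most
$C\si$. Therefore the sections of $S$ with $t$ fixed have measure
$\preceq T^{-n/2}$, and $|t|\,P(y,\xi)^{1/2}$ ranges in an interval of length
$C\si$. Moreover $|P(y,\xi)^{1/2}-E^{1/2}|\preceq1/\si$ on $S$, so that $|t|$
ranges in an interval of length $\preceq\si/\la$. Thus
$|S|\preceq\la^{-1}T^{-(n-1)/2}$, as required.

Finally we prove (iii). By (\ref{f: trivial}) we may assume that
$|s|\geq R/\la$. Set $F(E)=\e^{is\sqrt E}\chi(E/\la^2)$, so that
$2\pi F(H)=\int\wh F(-t)\,\e^{-itH}\wrt t$. Outside a region
$c|s|\leq\la|t|\leq C|s|$ the phase in the integral defining $\wh F$ is not
stationary, and
$$
|\wh F^{(m)}(t)|\leq C\la^{2+2m}\,(\la|s|+\la^2|t|)^{-N}\qquad\forall m,N.
$$
Choose $T\asymp|s|/\la$ and $\vartheta$ so that $\vartheta(t/T)=1$ on that
region. Then $2\pi F(H)$ differs from $\int F(E)\,K_{T,E}\wrt E$ by an operator
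whose norm $\opnorm{\cdot}{1;\infty}$ is bounded, by (\ref{f: trivial}).
Now (iii) follows from (ii).
\end{proof}

To treat the two evolution equations together, for $\nu$ in $\{1,2\}$ we set
$$
\om(E)=\la^{1-\nu}E^{\nu/2}\qquad\hbox{and}\qquad d=n+\nu-2.
$$
Denote by $\Pi$ the spectral projection of $H$ associated to
$[\la^2/100,100\la^2]$.

\begin{proposition} \label{p: model}
Suppose that $u=\Pi u$. The following hold:
\begin{enumerate}
\item[(i)] if the spectrum of $u$ with respect to $H$ lies in an interval of
length $\la$, then
$\norm{u}{L^{q_n}(B_1)}\preceq\la^{1/q_n}\norm{u}{2}$;
\item[(ii)] if $(r,q)$ is $d$-admissible, then
$$
\norm{\e^{it\om(H)}u}{L^r([0,1];L^q(B_1))}
\preceq\la^{n(1/2-1/q)-1/r}\,\norm{u}{2}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
First we prove (i). Fix $E\asymp\la^2$ in the interval, and $\theta$ in
$C_c^\infty(-1,1)$ with $\wh\theta\geq0$ and $\wh\theta(0)=1$. A dyadic
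partition in time writes $T_*\wh\theta(T_*(H-E))$ as a sum of $O(\log\la)$
operators of the form $K_{T,E}$. In the last of them $T\asymp\la^{-2}$ and
$\vartheta$ need not vanish near $0$, but the bound of
Lemma~\ref{l: kernels}~(ii) then follows from (\ref{f: trivial}). We
interpolate that bound with $\opnorm{K_{T,E}}{2;2}\leq CT$, and find that each
summand maps $L^{q_n'}(B_1)$ to $L^{q_n}(B_1)$ with norm
$\preceq\la^{-2/(n+1)}$. Hence $\wh\theta(T_*(H-E))$ does so with norm
$\preceq\la^{2/q_n}$, and its square root maps $L^2(\BR^n)$ to $L^{q_n}(B_1)$
with norm $\preceq\la^{1/q_n}$. Since $\wh\theta(T_*(\cdot-E))\geq1/2$ on the
spectrum of $u$, (i) follows.

To prove (ii), set $U(t)=\One_{B_1}\e^{it\om(H)}F(H/\la^2)$. If $\nu=2$ we take
$F(E)=\e^{-E/2}$, and if $\nu=1$ we take a real $F$ in $C_c^\infty(0,\infty)$
equal to $1$ on $[1/100,100]$. These operators are uniformly bounded on $L^2$.
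By Lemma~\ref{l: kernels} and (\ref{f: trivial}),
$$
\opnorm{U(t)U(t')^*}{1;\infty}\preceq\la^{n-d/2}\,|t-t'|^{-d/2}
\qquad\hbox{if }|t-t'|\leq R^{-10}.
$$
By the theorem of Keel and Tao \cite[Thm~1.2]{KT}, on time intervals of length
$R^{-10}$ the map $u\mapsto U(\cdot)u$ is bounded from $L^2$ to $L^rL^q$, with
norm $\preceq\la^{(n-d/2)(1/2-1/q)}$. This is the required power of $\la$, and
we sum over $O(R^{10})$ intervals.
\end{proof}

\subsection{Comparison of the regularised operators} \label{ss: comparison}

Throughout this subsection $E$ is in $[0,50\la^2]$. The next result is the
main step of the paper.

\begin{proposition} \label{p: increment}
If $0\leq j<J$, then
$$
\pm(H_{j+1}-H_j)\leq R^4\la\,\bigl(1+\de_j^2\,|H_j-E|\bigr).
$$
\end{proposition}

\begin{proof}
We drop the index $j$ from $H_j$, $\de_j$ and $\zeta_j$, and set $T=\de^2/R$,
$$
w=a_{2\de}-a_\de,\qquad V=H_{j+1}-H_j=-\Div(\zeta w\nabla\,\cdot\,).
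$$
By Lemma~\ref{l: reg}~(iii), the quadratic form
$$
Q(u)=\prodo{Vu}{u}+2C_0R^2\de^2\,\norm{\nabla u}{2}^2
$$
dominates $|\prodo{Vu}{u}|$. In particular, $Q^{1/2}$ is a seminorm. Note that
the second summand is at most $C\la\norm{u}{(1)}^2$. We estimate $Q$ in three
steps.

\emph{Step 1.} We claim that if $f$ is supported in $B_{r_j-2h}$, and
$\norm{f}{(N)}\leq C_N$ for all $N$, then
\begin{equation} \label{f: smoothing}
\int_0^TQ(\e^{-itH}f)\wrt t\leq CR^3\la\,T.
\end{equation}
Let $\vp_X$ be the packet of width $\de$ at $X$ with a fixed amplitude of unit
$L^2$ norm. By Plancherel's theorem, $f=\int c(X)\vp_X\wrt X$, where
$c(X)=(2\pi)^{-n}\prodo{f}{\vp_X}$ and $\norm{c}{2}\leq C$. By
(\ref{f: high}) and the support condition, the points which are not interior
give a negligible contribution.

Fix an interior point $X$, with associated $k$, $\rho$ and $\Theta$, and let
$\vp_X(t)$ be as in Proposition~\ref{p: WKB}. We write $\equiv$ for equality up
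to $R\La$ times a packet at $\Phi_t(X)$ and a negligible error. Recall that
$\vp_X(t)=\e^{i\Theta}U$ with $U=O_\de(\de^{-n/2})$. Since
$\zeta w=O_\de(R\de)$ and $1/\de\leq\La$,
$$
V\vp_X(t)\equiv\zeta\,w[\nabla\Theta]\,\vp_X(t).
$$
Set $\psi=k(\rho_{2\de}-\rho_\de)$, so that $\psi=O_\de(R\La\de^2)$. By
Lemma~\ref{l: reg}~(ii), both $a_\de[\nabla\Theta]$ and
$(a_\de+w)[\nabla\Theta+\nabla\psi]$ equal $k^2+O_\de(R^2\La^2\de^2)$.
Subtracting, we obtain
$$
w[\nabla\Theta]+2a_\de\nabla\Theta\cdot\nabla\psi
=O_\de(R^2\La^2\de^2)=O_\de(R\La).
$$
On the other hand, by Leibniz's rule and Proposition~\ref{p: WKB},
\begin{align*}
(i\partial_t-H)\bigl(\zeta\psi\,\vp_X(t)\bigr)
&\equiv2a_\de\nabla(\zeta\psi)\cdot\nabla\vp_X(t)
+\Div\bigl(a_\de\nabla(\zeta\psi)\bigr)\,\vp_X(t)\\
&\equiv2i\,\zeta\,(a_\de\nabla\Theta\cdot\nabla\psi)\,\vp_X(t).
\end{align*}
Here the term containing $\psi\,a_\de\nabla\zeta\cdot\nabla\Theta$ has been
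discarded because $\La\de^2/h\leq1$. Combining these formulae, we see that
$$
V\vp_X(t)\equiv-(\partial_t+iH)\bigl(\zeta\psi\,\vp_X(t)\bigr).
$$
Hence, up to a negligible error,
$$
\int_0^T\e^{itH}V\e^{-itH}\vp_X\wrt t
=-\Bigl[\e^{itH}\zeta\psi\,\vp_X(t)\Bigr]_0^T
+R\La\int_0^T\e^{itH}\wt\vp_X(t)\wrt t,
$$
where $\wt\vp_X(t)$ and $(R\La\de^2)^{-1}\zeta\psi\,\vp_X(t)$ are packets at
$\Phi_t(X)$. We integrate against $c(X)$ and use (\ref{f: Bessel}). This gives
$$
\Bigl\Vert\int_0^T\e^{itH}V\e^{-itH}f\wrt t\Bigr\Vert_2
\leq CR\La\,(\de^2+T)\leq CR^3\la\,T.
$$
Taking the inner product with $f$, we obtain (\ref{f: smoothing}).

\emph{Step 2.} Suppose that $\norm{u}{2}=1$, and that the spectrum of $u$ with
respect to $H$ lies in $[E',E'+1/T]\cap[0,100\la^2]$ for some $E'$. We claim that
\begin{equation} \label{f: window}
Q(u)\leq CR^3\la.
\end{equation}
Choose $\wt\zeta=O_h(1)$, equal to $1$ on $B_{r_j-3h}$ and supported in
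$B_{r_j-2h}$, and set $f=\wt\zeta u$. Then $\prodo{Vu}{u}=\prodo{Vf}{f}$, so it
suffices to bound $Q(f)$. Since
$\norm{[H,\wt\zeta]u}{(N)}\leq C\la/h\leq C/T$, Step~1 applies to both $f$ and
$T(H-E')f$. Set $v(t)=\e^{-it(H-E')}f$. Since $Q^{1/2}$ is a seminorm,
$$
Q(f)\leq\frac2T\int_0^TQ(v(t))\wrt t+2T\int_0^TQ(v'(t))\wrt t\leq CR^3\la,
$$
and (\ref{f: window}) follows.

\emph{Step 3.} Write a general $u$ in $H^1(\BR^n)$ as $u_\infty+\sum_mu_m$,
where $u_\infty$ has spectrum in $(100\la^2,\infty)$ and $u_m$ has spectrum in
$[E+m/T,E+(m+1)/T)\cap[0,100\la^2]$. Only indices with $|m|\leq\la$ occur. By
(\ref{f: window}) and Schwarz's inequality,
$$
Q\Bigl(\sum_mu_m\Bigr)\leq CR^3\la\log\la\sum_m(1+|m|)\,\norm{u_m}{2}^2
\leq CR^3\la\log\la\,\prodo{(1+T|H-E|)u}{u}.
$$
Finally, since $\de\leq\la\de^2$,
$$
Q(u_\infty)\leq CR\de\,\prodo{Hu_\infty}{u_\infty}
\leq CR\la\de^2\,\prodo{|H-E|u}{u}.
$$
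The required estimate follows, because $C\log\la\leq R$ for large $\la$.
\end{proof}

The absolute value is not operator monotone. The following lemma is a
substitute for this property.

\begin{lemma} \label{l: abs}
Suppose that $\cA$ and $\cB$ are two of the operators $H_j-E$, and that
$1\leq\tau\leq\la^2$. If $\pm(\cB-\cA)\leq(\tau+|\cA|)/4$, then
$\tau+|\cA|\leq R\,(\tau+|\cB|)$.
\end{lemma}

\begin{proof}
Set $S=(\tau+|\cA|)^{1/2}$. By uniform ellipticity, $S^2\leq C(\la^2+|\cB|)$.
Thus $S(\la^2+|\cB|)^{-1}S\leq C$, and $S(\cB-iy)^{-1}S$ is bounded for $y>0$.
If $y\geq\tau$, then $S(\cA-iy)^{-1}S$ has norm at most $2$, while
$S^{-1}(\cB-\cA)S^{-1}$ has norm at most $1/4$. By the resolvent identity,
$S(\cB-iy)^{-1}S$ has norm at most $4$. Taking imaginary parts, we get
$S\,y(\cB^2+y^2)^{-1}S\leq4$. Now
$$
\frac1{\tau+|x|}\leq\frac C{\la^2+|x|}+C\sum_y\frac y{x^2+y^2}
\qquad\forall x\in\BR,
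$$
where $y$ runs over the numbers $2^l\tau$ in $[\tau,\la^2]$. Hence
$S(\tau+|\cB|)^{-1}S\leq C\log\la\leq R$. This says that
$(\tau+|\cB|)^{-1/2}S$ has norm at most $R^{1/2}$. So does its adjoint, which
is the desired conclusion.
\end{proof}

\begin{proposition} \label{p: comparison}
We have $\la+|H_J-E|\preceq\la+|H_0-E|$.
\end{proposition}

\begin{proof}
Set $\cA_j=H_j-E$ and $\tau_j=\de_j^{-2}$. We prove by induction that
\begin{equation} \label{f: induction}
\tau_j+|\cA_j|\leq R\,(\tau_j+|\cA_0|).
\end{equation}
This is trivial for $j=0$. If it holds for all indices $i<j$, then, by
Proposition~\ref{p: increment},
$$
\pm(\cA_j-\cA_0)\leq\sum_{i<j}R^5\la\,(1+\de_i^2|\cA_0|)
\leq JR^5\la\de_j^2\,(\tau_j+|\cA_0|)\leq R^{-2}(\tau_j+|\cA_0|).
$$
Lemma~\ref{l: abs} gives $\tau_j+|\cA_0|\leq R(\tau_j+|\cA_j|)$. Hence
$\pm(\cA_j-\cA_0)\leq R^{-1}(\tau_j+|\cA_j|)$, and a second application of the
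lemma, with the two operators interchanged, gives (\ref{f: induction}). To
conclude, take $j=J$ and observe that $\la\leq\tau_J\leq4R^8\la$.
\end{proof}

\section{Spectral clusters and Strichartz estimates on Riemannian manifolds}

We now return to $M$. We keep the notation $H$, $\Pi$ and $\om$ of
Subsection~\ref{ss: kernels}, and fix $\zeta$ in $C_c^\infty(B_1)$ equal to $1$
on $B_{1/2}$. Take the charts centred at the points of a maximal
$1/4$-separated subset of $M$. The corresponding sets $B_{1/2}$ cover $M$, and
the sets $B_4$ have bounded overlap.

\begin{lemma} \label{l: transfer}
Suppose that $E$ is in $[\la^2/50,50\la^2]$ and that $u$ is in the domain of
$\cL$. In one of the charts set $v=\zeta u$ and
$$
N_E(u)=\norm{u}{L^2(B_4)}+\la^{-1}\norm{(\cL-E)u}{L^2(B_4)}.
$$
Then
\begin{enumerate}
\item[(i)] $\prodo{(1+\la^{-1}|H-E|)v}{v}\preceq N_E(u)^2$;
\item[(ii)] $\norm{v-\Pi v}{(2)}\leq C\la^{-1/2}N_E(u)$.
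\end{enumerate}
\end{lemma}

\begin{proof}
By the interior $W^{2,2}$ estimate and interpolation,
$\norm{\nabla^mu}{L^2(B_2)}\leq C\la^mN_E(u)$ for $m\leq2$. Now
$$
(H_j-E)v=(\cL-E)v+(a-a_{\de_j})^{kl}\partial_k\partial_lv
-(\partial_ka_{\de_j}^{kl})\,\partial_lv,
$$
so that $\norm{(H_j-E)v}{2}\leq CR\de_j\la^2N_E(u)$ by Lemma~\ref{l: reg}~(i).
For $j=0$ the bound is $CR\la N_E(u)$, and (i) follows from
Proposition~\ref{p: comparison}. For $j=J$ it is at most $C\la^{3/2}N_E(u)$.
Since $|H-E|\geq c(\la^2+H)$ on the kernel of $\Pi$, (ii) follows from
(\ref{f: Sob}).
\end{proof}

We shall also use Sobolev's inequality in the form
\begin{equation} \label{f: Sobolev}
\norm{v}{q}\leq C\la^{n(1/2-1/q)}\,\norm{v}{(2)}.
\end{equation}
It holds when $0\leq n(1/2-1/q)<2$, hence for $q=q_n$ and for every $q$ which
occurs in a $d$-admissible pair.

\begin{theorem} \label{t: cluster}
Suppose that $M$ satisfies (\ref{f: bg}), that $q$ is in $[2,\infty]$, and that
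$\gamma>\gamma(q)$. Then there exists a constant $C$, depending only on $n$,
$\kappa$, $\iota$, $q$ and $\gamma$, such that
$$
\opnorm{\One_{[\la,\la+1]}(\sqrt\cL)}{2;q}\leq C\,\la^{\gamma}
\qquad\forall\la\in[1,\infty).
$$
\end{theorem}

\begin{proof}
By (\ref{f: ultra}) we may assume that $\la$ is large. It suffices to treat
$q=q_n$. Indeed, smaller exponents follow by interpolation with $L^2(M)$, and
larger ones from (\ref{f: ultra}) with $p=q_n$ and $t=\la^{-2}$. Note that
$$
\gamma(q_n)=1/q_n=n(1/2-1/q_n)-1/2.
$$

Suppose that $u$ is in the range of the projection, and set $E=\la^2$. In each
chart write $\Pi v=\sum_{|m|\leq C\la}v_m$, where $v_m$ has spectrum in
$[E+m\la,E+(m+1)\la)$. By Proposition~\ref{p: model}~(i), Schwarz's inequality
and Lemma~\ref{l: transfer}~(i),
$$
\norm{\Pi v}{L^{q_n}(B_1)}
\preceq\la^{1/q_n}\Bigl[\log\la\sum_m(1+|m|)\norm{v_m}{2}^2\Bigr]^{1/2}
\preceq\la^{1/q_n}N_E(u).
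$$
The same bound holds for $v-\Pi v$, by Lemma~\ref{l: transfer}~(ii) and
(\ref{f: Sobolev}). The sum of $N_E(u)^2$ over all charts is at most
$C\norm{u}{2}^2$. Since $q_n\geq2$, we conclude that
$\norm{u}{q_n}\leq C\la^{1/q_n+c\vep}\norm{u}{2}$. Here $c$ depends only on
$n$, and $\vep$ is arbitrary.
\end{proof}

\begin{theorem} \label{t: Str}
Suppose that $M$ satisfies (\ref{f: bg}), that $\nu$ is $1$ or $2$, that
$(r,q)$ is $(n+\nu-2)$-admissible, and that $s>n(1/2-1/q)-1/r$. Then there
exists a constant $C$, depending only on $n$, $\kappa$, $\iota$, $q$ and $s$,
such that
$$
\norm{\e^{it\cL^{\nu/2}}f}{L^r([0,1];L^q(M))}\leq C\,\norm{(1+\cL)^{s/2}f}{2}
$$
for every $f$ in the domain of $\cL^{s/2}$.
\end{theorem}

\begin{proof}
Set $s_0=n(1/2-1/q)-1/r$. It suffices to show that, if $\la$ is large and the
spectrum of $f$ with respect to $\cL$ lies in $[\la^2,4\la^2]$, then
\begin{equation} \label{f: dyadic}
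\norm{\e^{it\om(\cL)}f}{L^r([0,1];L^q(M))}\preceq\la^{s_0}\,\norm{f}{2}.
\end{equation}
Indeed, if $\nu=2$, we rescale time and sum over $O(\la)$ intervals of length
$1/\la$, and obtain the same bound for $\e^{it\cL}f$. In both cases we then sum
over dyadic $\la$, with $\vep$ small, and use (\ref{f: ultra}) for the low
frequencies.

Choose a Schwartz function $\theta$ such that $|\theta|\geq1$ on $[0,1]$ and
$\wh\theta$ is supported in $[-1,1]$. Set $u(t)=\theta(t)\,\e^{it\om(\cL)}f$.
Its Fourier transform in time is $\wh u(\tau)=\wh\theta(\tau-\om(\cL))f$. This
vanishes unless $\tau=\om(E)$ for some $E=E(\tau)$ in $[\la^2/2,5\la^2]$, and
$\norm{(\cL-E)\wh u(\tau)}{2}\leq C\la\norm{\wh u(\tau)}{2}$. In each chart set
$$
v(t)=\zeta u(t)\qquad\hbox{and}\qquad
\cN^2=\int N_{E(\tau)}\bigl(\wh u(\tau)\bigr)^2\wrt\tau.
$$
The sum of $\cN^2$ over all charts is at most $C\norm{f}{2}^2$. Since
$q,r\geq2$, estimate (\ref{f: dyadic}) will follow from
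\begin{equation} \label{f: chart}
\norm{v}{L^r([0,1];L^q(B_1))}\preceq\la^{s_0}\cN.
\end{equation}

The function $v-\Pi v$ has time frequencies at most $C\la$. By Bernstein's
inequality in time, (\ref{f: Sobolev}) and Lemma~\ref{l: transfer}~(ii), its
norm in $L^rL^q$ is at most
$$
C\la^{1/2-1/r}\,\la^{n(1/2-1/q)}\,\la^{-1/2}\,\cN=C\la^{s_0}\cN.
$$
Next, set $z(t)=\e^{-it\om(H)}\Pi v(t)$. Since
$|\om(H)-\om(E)|\leq C\la^{-1}|H-E|$, the spectral theorem and
Lemma~\ref{l: transfer}~(i) give
$$
\int(1+|\tau|)\,\norm{\wh z(\tau)}{2}^2\wrt\tau
=\int\prodo{(1+|\om(H)-\tau|)\Pi\wh v(\tau)}{\wh v(\tau)}\wrt\tau\preceq\cN^2.
$$
Since $\wh z$ is supported in $[-C\la,C\la]$, Schwarz's inequality yields
$\int\norm{\wh z(\tau)}{2}\wrt\tau\preceq\cN$. Finally,
$$
\Pi v(t)=\frac1{2\pi}\int\e^{it\tau}\,\e^{it\om(H)}\wh z(\tau)\wrt\tau.
$$
Minkowski's inequality and Proposition~\ref{p: model}~(ii) now give
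(\ref{f: chart}).
\end{proof}

\begin{remark} \label{r: sharp}
Both conditions in (\ref{f: bg}) are needed in Theorem~\ref{t: cluster}, already
for $n=2$, where $\gamma(6)=1/6$. Consider metrics
$\mathrm{d}s^2+f(s)^2\mathrm{d}\theta^2$, with $\theta$ in $\BR/2\pi\BZ$. Their
curvature is $-f''/f$. Let $k$ be a large integer.

(i) The first example is a variant of those in \cite{SmS}. On the torus, let
$f$ be a mollification of $2-|\sin s|$ at scale $1/k$. The curvature is at
least $-1$, and the metric is uniformly equivalent to the flat one. Let $u$ be
the lowest eigenfunction of the form $U(s)\e^{ik\theta}$, with eigenvalue
$\la^2$. A test function supported in $|s|\leq k^{-2/3}$ shows that
$k^2/4\leq\la^2\leq k^2/4+Ck^{4/3}$. Since
$k^2/f^2\geq k^2/4+ck^2|\sin s|-Ck$, half of the $L^2$ mass of $u$ lies where
$|\sin s|\leq Ck^{-2/3}$. Hence $\norm{u}{6}\geq c\la^{2/9}\norm{u}{2}$. Thus a
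lower bound on the volume of unit balls cannot replace the bound on the
injectivity radius.

(ii) On the cylinder, let $f(s)=F(ks)$, where $F$ is smooth, even and convex,
equals $1$ on $[-4,4]$, and is a multiple of $\e^{|s|}$ for large $|s|$. The
curvature is nonpositive, and the injectivity radius is at least $\pi$. The
operator $U\mapsto-(FU')'/F$ on $L^2(F\wrt s)$ has essential spectrum
$[1/4,\infty)$, and the bottom of its spectrum is at most $(\pi/8)^2<1/4$. So
it has an eigenfunction $U$, with positive eigenvalue. Then $u=U(ks)$ is an
eigenfunction of $\cL$ with $\la\asymp k$, and
$\norm{u}{6}\geq c\la^{1/3}\norm{u}{2}$.
\end{remark}

\section{Spectral multipliers}

In this section we deduce a multiplier theorem from Theorem~\ref{t: cluster}
and finite propagation speed, along known lines (compare \cite{SeS,COSY,T1}).
Denote by $b$ the bottom of the spectrum of $\cL$, which is bounded in terms of
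$n$ and $\kappa$, and set $\cD=\sqrt{\cL-b}$. If $F$ is even and $\wh F$ is
supported in $[-t,t]$, then the kernel of $F(\cD)$ vanishes at distance greater
than $t$ from the diagonal \cite{CGT}. Fix nonnegative $\alpha$ and $\beta$
such that
\begin{equation} \label{f: growth}
\mu\bigl(B(x,r)\bigr)\leq C\,r^\alpha\,\e^{2\beta r}
\qquad\forall r\geq1\quad\forall x\in M.
\end{equation}
Fix also a measurable partition $\{Q_z\}$ of $M$ with
$B(z,1/2)\subseteq Q_z\subseteq B(z,1)$. We denote by $\ell^r(L^p)$ the space
of all $f$ for which the sequence $\norm{f}{L^p(Q_z)}$ is in $\ell^r$, and set
$[F]_\gamma=\norm{(1+|\cdot|)^\gamma F}{L^2(\BR)}$.

\begin{lemma} \label{l: restriction}
Suppose that $1\leq p\leq q_n'$, that $\gamma>n(1/p-1/2)-1/2$, and that $F$ is
an even function with $\wh F$ supported in $[-t,t]$, where $t\geq1$. Then
\begin{enumerate}
\item[(i)] $\norm{F(\cD)f}{2}\leq C\,t^{1/2}\,[F]_\gamma\,\norm{f}{\ell^2(L^p)}$;
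\item[(ii)] $\opnorm{F(r\cD)}{p;2}\leq C\,t^{1/2}\,[F]_\gamma\,r^{-n(1/p-1/2)}$
for every $r$ in $(0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an even Schwartz function $G\geq\One_{[-1,1]}$ with $\wh G$ supported in
$[-1,1]$, and set $G_k=G(\cdot-k)+G(\cdot+k)$. By Theorem~\ref{t: cluster},
(\ref{f: ultra}) and duality, $\opnorm{G_k(\cD)}{p;2}\leq C(1+k)^\gamma$. The
supports of the functions $G_k(\cD)(f\One_{Q_z})$ have bounded overlap, so that
$$
\norm{\One_{[k,k+1)}(\cD)f}{2}\leq\norm{G_k(\cD)f}{2}
\leq C(1+k)^\gamma\norm{f}{\ell^2(L^p)}.
$$
Now (i) follows by orthogonality, because Bernstein's inequality gives
$$
\sum_{k\geq0}(1+k)^{2\gamma}\sup_{[k,k+1]}|F|^2
\leq C\,[F]_\gamma\bigl([F]_\gamma+[F']_\gamma\bigr)\leq C\,t\,[F]_\gamma^2.
$$
To prove (ii), apply (i) to the metric $r^{-2}g$, which still satisfies
(\ref{f: bg}), and note that $\norm{f}{\ell^2(L^p)}\leq\norm{f}{p}$.
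\end{proof}

Fix a smooth even function $\chi$, supported in $\{1/2\leq|\cdot|\leq2\}$, whose
dilates $\chi(2^{-k}\cdot)$, $k\in\BZ$, sum to $1$ on $\BR\setminus\{0\}$. We
measure the H\"ormander condition at infinity by
$$
\norm{m}{\mathrm{Horm}_\infty(s)}=\norm{m}{\infty}
+\sup_{t\geq1}\norm{\chi\,m(t\,\cdot)}{H^s(\BR)}.
$$

\begin{theorem} \label{t: mult}
Suppose that $M$ satisfies (\ref{f: bg}), that $1<p\leq2(n+1)/(n+3)$, that
$s>n(1/p-1/2)$, and that $m$ is even. The following hold:
\begin{enumerate}
\item[(i)] $m(\cD)$ maps $L^p(M)$ to $L^p(M)+L^2(M)$, with norm at most
$C\norm{m}{\mathrm{Horm}_\infty(s)}$;
\item[(ii)] if $W>(2/p-1)\beta$, the function $m$ is holomorphic in the strip
$|\mathrm{Im}\,z|<W$, and
$\sup_{|y|<W}\norm{m(\cdot+iy)}{\mathrm{Horm}_\infty(s)}<\infty$, then $m(\cD)$
is bounded on $L^p(M)$ and on $L^{p'}(M)$.
\end{enumerate}
\end{theorem}

\begin{proof}
First we prove (i), assuming that $\norm{m}{\mathrm{Horm}_\infty(s)}=1$. Choose
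$p_0$ in $(1,p)$ and $\gamma$ such that $n(1/p_0-1/2)<\gamma+1/2<s$, and set
$\theta=s-\gamma-1/2$. Set also $\psi(z)=z\e^{-z}$ and
$\Psi_k=\psi(4^{-k}\cL)$. Then
$$
m(\cD)=F_0(\cD)+\sum_{k\geq1}\Psi_k\,F_k(2^{-k}\cD)\,\Psi_k,
$$
where $F_0$ is bounded with compact support, and
$F_k(x)=\chi(x)m(2^kx)\psi(x^2+4^{-k}b)^{-2}$. By (\ref{f: ultra}), $F_0(\cD)$
maps $L^p(M)$ to $L^2(M)$. The other $F_k$ are uniformly bounded in $H^s(\BR)$
and supported in $[-2,2]$. A dyadic decomposition of $\wh F_k$ gives
$F_k=\sum_{l\geq0}F_{k,l}$, where $F_{k,l}$ is even, its Fourier transform is
supported in $[-2^l,2^l]$, and $[F_{k,l}]_\gamma\leq C2^{-ls}$. Set
$T_{k,l}=F_{k,l}(2^{-k}\cD)$.

If $l>k$, then Lemma~\ref{l: restriction}, with $t=2^{l-k}$ and $r=1$, gives
$\opnorm{T_{k,l}}{p;2}\leq C2^{-l\theta}$. These terms sum to an operator
bounded from $L^p(M)$ to $L^2(M)$.

If $l\leq k$, we apply the lemma to $F_{k,l}(2^{-l}\cdot)$, with exponent $p_0$,
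$t=1$ and $r=r_k=2^{l-k}$. Denote by $A_r$ the operator of averaging over balls
of radius $r$. By finite propagation speed,
$$
\bigl(A_{r_k}|T_{k,l}f|^2\bigr)^{1/2}
\leq C\,2^{-l\theta}\,\bigl(A_{2r_k}|f|^{p_0}\bigr)^{1/p_0}.
$$
Since $\int|uv|\wrt\mu\leq C\int(A_r|u|^2)^{1/2}(A_r|v|^2)^{1/2}\wrt\mu$, for
fixed $l$ the sum over these $k$ of $|\prodo{T_{k,l}\Psi_kf}{\Psi_ku}|$ is at most
$$
C\,2^{-l\theta}\,
\Bigl\Vert\Bigl(\sum_k(A_{2r_k}|\Psi_kf|^{p_0})^{2/p_0}\Bigr)^{1/2}\Bigr\Vert_p\,
\Bigl\Vert\Bigl(\sum_kA_{r_k}|\Psi_ku|^2\Bigr)^{1/2}\Bigr\Vert_{p'}.
$$
We remove the averages from the first factor by the Fefferman--Stein inequality
for the local maximal operator. We remove them from the second by duality and
the maximal theorem on $L^{(p'/2)'}(M)$. The square function
$(\sum_k|\Psi_kf|^2)^{1/2}$ is bounded on $L^p(M)$ and on $L^{p'}(M)$, by
Khintchine's inequality, because $\cL$ has a bounded holomorphic functional
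calculus of angle less than $\pi/2$ on these spaces \cite{Co}. The product is
therefore at most $C2^{-l\theta}\norm{f}{p}\norm{u}{p'}$. Summing over $l$, we
obtain (i).

Next we prove (ii); constants may now depend on $m$, $W$ and
(\ref{f: growth}). Choose a smooth even function $\vartheta$, supported in
$[-3/4,3/4]$, whose integer translates sum to $1$. Define $m_j$ by
$\wh m_j=\vartheta(\cdot-j)\,\wh m$. The function $m_0$ is the convolution of
$m$ with a Schwartz function, so $\norm{m_0}{\mathrm{Horm}_\infty(s)}$ is
finite. Moreover, $m_0(\cD)(f\One_{Q_z})$ is supported in $B(z,2)$. By (i),
H\"older's inequality and bounded overlap, $m_0(\cD)$ is bounded on $L^p(M)$.

Fix $y$ such that $(2/p-1)\beta<y<W$. For $j\geq1$ a shift of contour gives
$$
m_j=\e^{-yj}\,K_j*m(\cdot-iy),\qquad
\wh K_j(t)=\e^{-y(t-j)}\,\vartheta(t-j).
$$
Here $|K_j|$ is rapidly decreasing and independent of $j$, and $\wh K_j$
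vanishes on $[-1/4,1/4]$. Hence, for $k\geq1$, the convolution of $K_j$ with
$\chi(2^{-k}\cdot)\,m(\cdot-iy)$ has $L^2$ norm at most $C2^{k(1/2-s)}$, and it
is $O(|x|^{-N})$ for $|x|\geq2^{k+2}$ and all $N$. The remaining part of
$m(\cdot-iy)$ is bounded with compact support. Summing over $k$, we get
$[m_j]_\gamma\leq C\e^{-yj}$.

Set $S_j=(m_j+m_{-j})(\cD)$, and note that $m_{-j}(x)=m_j(-x)$. By
Lemma~\ref{l: restriction}~(i), $S_j$ maps $\ell^2(L^p)$ to $\ell^2(L^2)$ with
norm at most $Cj^{1/2}\e^{-yj}$. By (\ref{f: growth}), the support of
$S_j(f\One_{Q_z})$ meets at most $N_j=Cj^\alpha\e^{2\beta j}$ sets of the
partition. So $S_j$ maps $\ell^1(L^p)$ to $\ell^1(L^2)$, with an additional
factor $N_j^{1/2}$ in the norm. By interpolation,
$$
\norm{S_jf}{p}\leq C\,\norm{S_jf}{\ell^p(L^2)}
\leq C\,j^{1/2}\,\e^{-yj}\,N_j^{1/p-1/2}\,\norm{f}{p}.
$$
These bounds are summable by the choice of $y$. Thus $m(\cD)$ is bounded on
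$L^p(M)$, and, by duality, on $L^{p'}(M)$.
\end{proof}

\begin{remark}
If $M$ is compact, then $b=0$ and $L^2(M)\subseteq L^p(M)$. Thus (i) gives the
multiplier theorem of Seeger and Sogge \cite{SeS}, with a constant that depends
on $M$ only through $n$, $\kappa$, $\iota$ and $\mu(M)$. In particular, the
same is true of the $L^p$ bound for the Bochner--Riesz means of every order
greater than the critical index $n(1/p-1/2)-1/2$, for $1<p\leq q_n'$.
\end{remark}

\end{document}
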